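\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}\newcommand{\A}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\ee}{\mathbf{e}}
\newcommand{\KK}{\mathcal{K}}\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Sha}{Sha}

\title[The Kohnen--Ono bound in every degree]{Indivisibility of class numbers of totally real fields: the Kohnen--Ono bound in every degree}
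\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F$ be a totally real field, let $n\geq 2$ and let $p>n$ be a prime. We prove that $\gg X^{1/(2n-2)}/\log X$ totally real $S_n$-extensions $K/F$ of degree $n$ and discriminant at most $X$ satisfy $p\nmid h(K)/h(F)$. Completions may be prescribed, the same holds for ray class numbers, and there is no non-emptiness assumption. For cubic fields we obtain $X^{1/2-\varepsilon}$ for arbitrarily large $X$. The case $n=2$ gives the Kohnen--Ono bound for the CM extensions of any totally real field at any odd prime, and settles a conjecture of Ho\`ang. The proof uses a modular form whose coefficients involve $L$-values of fields of degree $n$, and a congruence between Jacquet--Rallis orbital integrals which lowers the level of its Kolyvagin derivatives.
\end{abstract}

\maketitle

\section*{Introduction}

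The heuristics of Cohen, Lenstra and Martinet \cite{CM} predict that a prime $p>n$ fails to divide the class number of a positive proportion of the $S_n$-fields of degree $n$. For imaginary quadratic fields, Hartung \cite{Ha} found infinitely many examples, and Kohnen and Ono \cite{KO} found $\gg\sqrt X/\log X$ of discriminant at most $X$ in absolute value. Ono \cite{On} and Byeon \cite{By} did the same for real quadratic fields. Wiles \cite{Wi} and Beckwith \cite{Be} added local conditions in the imaginary case. In higher degree, the results of Bhargava \cite{Bh} and Ho--Shankar--Varma \cite{HSV} concern the prime $2$.

Two recent papers extend the Kohnen--Ono bound. Lecouturier and Maire \cite{LM} treat ray class groups of real quadratic fields, and Ho\`ang \cite{Ho}, improving on Takai, treats CM quadratic extensions of a totally real field. In both, the general theorem assumes that one suitable Fourier coefficient is a $p$-adic unit, and this is then checked in special cases. Here we prove a bound of this type in every degree, over every totally real field, without such an assumption.

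\medskip

Fix a totally real field $F$, an integer $n\geq2$ and a prime $p>n$. A \emph{local specification} $\LL$ is a family of \'etale $F_v$-algebras $L_v$ of degree $n$, indexed by a finite set of finite places. Let $\KK(\LL)$ be the set of totally real extensions $K/F$ of degree $n$, with Galois closure of group $S_n$, such that $K\otimes F_v\simeq L_v$ at these places. We write $D_K$ for the norm of the discriminant of $K/F$, and $h_{\mathfrak m}$ for the ray class number of modulus $\mathfrak m$.

\begin{Theorem}\label{main}
Let $S$ be a finite set of finite places of $F$ containing those above $p$. Let $\LL$ be a local specification, defined at least on $S$, with $\mu_p(L_v)=\mu_p(F_v)$ for $v\in S$. Consider the set
$$\mathcal D=\{K\in\KK(\LL)\text{ s.t. } p\nmid h_{\mathfrak m}(K)/h_{\mathfrak m}(F)\text{ for every modulus $\mathfrak m$ of $F$ supported on }S\}.$$
Then
$$\#\{K\in\mathcal D\text{ with } D_K\leq X\}\gg \frac{X^{1/(2n-2)}}{\log X}.$$
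\end{Theorem}

The condition at $v\in S$ can always be met: take $L_v$ to be a field if $\mu_p\subset F_v$, and $F_v^n$ otherwise. Nothing is assumed on the class group of $F$. In particular:

\begin{Corollary}
For every $n\geq2$ and every prime $p>n$, there are $\gg X^{1/(2n-2)}/\log X$ totally real $S_n$-fields of degree $n$ and discriminant at most $X$ whose class number is prime to $p$.
\end{Corollary}

For cubic fields we reach the exponent of Kohnen and Ono, though not for every $X$.

\begin{Theorem}\label{cubic}
In Theorem \ref{main}, let $F=\Q$ and $n=3$. Then $\sum_{K\in\mathcal D}D_K^{-\sigma}$ diverges for all $\sigma<\frac12$. Hence for every $\varepsilon>0$ there are arbitrarily large $X$ such that $\mathcal D$ contains $X^{1/2-\varepsilon}$ fields of discriminant at most $X$.
\end{Theorem}

Theorem \ref{main} is the case of the trivial character in Theorem \ref{general} below. Another character gives the following.

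\begin{Corollary}\label{corCM}
For every totally real field $F$ and every odd prime $p$, there are $\gg\sqrt X/\log X$ CM quadratic extensions $M/F$ with $D_M\leq X$ and $p\nmid h(M)/h(F)$.
\end{Corollary}

For $F\neq\Q$, Ho\`ang proves this for all but finitely many $p$, with constants independent of $p$. He conjectures that for real quadratic $F$ it holds uniformly for all odd $p$ \cite[Introduction]{Ho}. Corollary \ref{corCM} supplies the missing primes.

\begin{remark}
These bounds remain far from a positive proportion, and the method needs both $p>n$ and real places. The condition on $S$ excludes a split modulus $\ell\equiv1\pmod p$, so Theorem \ref{main} does not contain the theorem of \cite{LM}.
\end{remark}

The proof has three steps.

In the first, we build a modular form whose coefficients are sums of values $L(1-k,\chi|_K)$ over totally real $K$ of degree $n$ (Theorem \ref{modular}). For $n=2$ and $F=\Q$ it is essentially Cohen's series \cite{Co} times a theta function. We combine Siegel's treatment of constant terms \cite{Si} with an induction on Jacquet--Rallis spaces taken from W.~Zhang \cite{Z1,Z2} and Beuzart-Plessis \cite{BP}.

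In the second, we twist $\chi$ by a character of $p$-power order ramified at one place $q$ and differentiate, as in the work of Gross \cite{Gr} and Kolyvagin \cite{Ko}. If all the relative $L$-values were divisible by $p$, the leading part of the derivative would have level prime to $q$ (Theorem \ref{local}). But Galois cohomology lets us choose $q$ so that its first terms cancel (Proposition \ref{kolyvagin}), against Sturm's bound. This produces one field of $\mathcal D$.

In the third, we use the minimal nilpotent orbit to pass from this field to a field ramified at a given place $v$, of discriminant $\ll Nv^{2n-2}$. It replaces the operators $U_\ell$ and $V_\ell$ of \cite{KO}. The use of the $q$-expansion principle is close to that of Bruinier \cite{Br}.

\section*{Notation}

We put $d=[F:\Q]$ and $\ee(x)=e^{2\pi ix}$, and we identify $\mathbf C$ with $\overline\Q_p$. Let $E=\Q_p^{\rm ur}(\zeta_p)$, with integers $\OO$, uniformizer $\pi$, residue field $\F$ and valuation normalized by $\val(\pi)=1$. Galois cohomology over $\OO$ is defined by extension of scalars from a finite extension of $\Z_p$. We write $\omega$ for the mod $p$ cyclotomic character and $\Fr$ for arithmetic Frobenius. A character is \emph{even} if it kills every complex conjugation.

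At a finite place $w$, we write $O_w$ for the integers, $\varpi$ for a uniformizer and $e$ for the standard additive character. Finally, $\A$ denotes finite ad\`eles and $\Sc$ denotes Schwartz functions.

\section{Arithmetic background}

\subsection{Relative Galois cohomology}

Let $S$ contain the places above $p$. Let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and $\infty$. As $p\nmid n$, restriction and corestriction give
$$R\Gamma(G_{K,S},\cdot)=R\Gamma(G_{F,S},\cdot)\oplus R\Gamma_S(K/F,\cdot).$$
Let $\xi:G_{F,S}\to\F^\times$ be even and put $\xi^*=\xi^{-1}\omega$. We call $\LL$ \emph{admissible} if it is defined on $S$ and $H^0(L_v,\xi^*)=H^0(F_v,\xi^*)$ for $v\in S$. We call $K\in\KK(\LL)$ \emph{good} if $H^1_S(K/F,\xi)=H^2_S(K/F,\xi)=0$.

\begin{thm}\label{general}
If $\LL$ is admissible, there are $\gg X^{1/(2n-2)}/\log X$ good fields with $D_K\leq X$.
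\end{thm}

Admissibility says that the relative local $H^2$ vanish on $S$. By Poitou--Tate duality, $H^2_S(K/F,\xi)$ is then dual to the group $\Sha(K)\subset H^1_S(K/F,\xi^*)$ of classes locally trivial on $S$.

\subsection{Reductions}\label{reductions}

Let $F_\xi$ be the field cut out by $\xi$ and $\omega$. Fix a finite set $S'$ of primes generating the class group of $F$, and let $\mathcal E$ be the group of $S'$-units. Suppose that $q\notin S\cup S'$ splits in $F(\mu_{p^N},\mathcal E^{1/p^N})$. By class field theory, $F$ has a cyclic extension of degree $p^N$ which is totally ramified at $q$ and unramified elsewhere.

We enlarge $S$ and $\LL$ as follows, always using new places.
\begin{itemize}
\item Take such a place $q_0$ for $N=1$, split in $F_\xi$, and let $\psi_0$ be a corresponding character of order $p$. Add $q_0$ to $S$ and let $L_{q_0}$ be the unramified field. The specification remains admissible.
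\item At three places split in $F_\xi$, prescribe the unramified types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$. Every totally real \'etale algebra satisfying $\LL$ is now a field $K\in\KK(\LL)$, and its closure $\widetilde K$ satisfies $\Gal(\widetilde KF_\xi/F_\xi)=S_n$.
\item Fix a set $P$ of $n+1$ odd rational primes, and prescribe a field at every place above $P$.
\end{itemize}
Let $\rho_K$ be the standard representation of $\Gal(\widetilde K/F)$ over $\F_p$, of dimension $n-1$. Its restriction to $G_{F_\xi}$ is absolutely irreducible and non-trivial, so $H^0_S(K/F,\xi)=0$. Since $\xi$ is even, the Euler characteristic formula shows that $H^1_S(K/F,\xi)$ and $H^2_S(K/F,\xi)$ have the same dimension. As $H^1$ grows with $S$, a field which is good for the new $S$ is good for the old one. We may therefore keep the enlarged data, and we write $\KK=\KK(\LL)$.

\subsection{$L$-values and their tame derivatives}

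Fix a multiple $k\geq4$ of $p-1$. Let $\chi$ be the product of $\psi_0$ and the Teichm\"uller lift of $\xi$. Then $T=\OO(\chi)(k)$ reduces to $\xi$. Put
$$\theta_K=L_S(1-k,\chi|_K)/L_S(1-k,\chi).$$

A \emph{Kolyvagin place of level $N$} is a place $q\notin S\cup S'$ which splits in $F_\xi(\mu_{p^N},\mathcal E^{1/p^N})$ and has $\psi_0(q)\neq1$. It comes with a character $\Psi$ onto a cyclic group $\Delta=\langle1+t\rangle$ of order $p^N$, totally ramified at $q$ and unramified elsewhere. Put
$$\Lambda=\OO[\Delta],\qquad z=\chi(q)Nq^{k-1},\qquad u=1-z,\qquad \PP_K=\prod_{w\mid q}(1-z^{f(w/q)}).$$
Since $f(w/q)<p$, each factor of $\PP_K$ has valuation $1$, as has $u$.

Write $a\mapsto a(0)$ for the augmentation of $E[\Delta]$. Let $\partial:E[\Delta]\to E$ be the linear map with $\partial((1+t)^j)=j$ for $0\leq j<p^N$. On $\Lambda$ it satisfies $\partial(ab)\equiv a(0)\partial b+b(0)\partial a \pmod{p^N}$. Set
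$$\widetilde\theta_K=\frac{L_{S\cup q}(1-k,\chi\Psi|_K)}{L_{S\cup q}(1-k,\chi\Psi)}\in E[\Delta],\qquad \theta'_K=\frac{u}{\PP_K}\,\partial\widetilde\theta_K .$$
Note that $\widetilde\theta_K(0)=\theta_K\PP_K/u$.

We need the equivariant Tamagawa number conjecture at $1-k$. It is a theorem of Johnston and Nickel \cite[Theorem 1.3]{JN}, which rests on work of Wiles and of Dasgupta and Kakde. We state it in its \'etale form, after a change of coefficients.

\begin{thm}\label{etnc}
Let $K$ be totally real, let $R$ be $\OO$ or $\Lambda$, and let $\eta:G_{K,S}\to R^\times$ be even of finite order. Then $R\Gamma(G_{K,S},R(\eta)(k))$ is perfect with torsion cohomology, and $L_S(1-k,\eta)$ generates its inverse determinant.
\end{thm}

For $K\in\KK$, the relative complexes have residual cohomology only in degrees $1$ and $2$. They are thus represented by square matrices, whose determinants are $\theta_K$ and $\widetilde\theta_K$ up to units. Hence $\widetilde\theta_K\in\Lambda$, and $\val\theta_K$ is the length of $H^2_S(K/F,T)$. In particular, \emph{$K$ is good if and only if $\theta_K$ is a unit}. Let $m(K)$ be the least $m\geq0$ such that $\pi^m$ kills this module, and put $\mu(K)=\val\theta_K-m(K)\geq0$.

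\begin{prop}\label{kolyvagin}
Let $K,K_1,\dots,K_j\in\KK$ be fields which are not good. Assume that some place $v\notin S$ is unramified in $K$ and ramified in every $K_i$. For all large $N$, there are infinitely many Kolyvagin places of level $N$ such that
$$\val\theta'_K=\mu(K)-1\quad\text{and}\quad\val\theta'_{K_i}\geq\mu(K_i)\text{ for all }i.$$
\end{prop}

\begin{proof}
Let $K'$ be one of these fields, and put $m=m(K')\geq 1$. Represent $R\Gamma_S(K'/F,T)$ by $M=\mathrm{diag}(\pi^{m_1},\dots,\pi^{m_a})$ with all $m_i\geq1$. Modulo $\pi$, the basis of the source is a basis $(x_i)$ of $H^1_S(K'/F,\xi)$, and the coordinates of the target are a basis $(y_i)$ of $\Sha(K')$. By Shapiro's lemma we view them as classes over $F$ with values in $\xi\otimes\rho_{K'}$ and $\xi^*\otimes\rho_{K'}$.

Let $q$ be a Kolyvagin place split in $K'$. The cone of $R\Gamma_S(K'/F,T)\to R\Gamma_{S\cup q}(K'/F,T)$ is multiplication by $u$ on $\OO^{n-1}$. So the complex defining $\widetilde\theta_{K'}$ is represented by a matrix congruent modulo $t^2$ to
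$$M_q+tM',\qquad M_q=\begin{pmatrix}M&U\\0&u\end{pmatrix},\qquad M'=\begin{pmatrix}*&*\\V&*\end{pmatrix}.$$
Differentiating the determinant, we get for large $N$
$$\theta'_{K'}/\theta_{K'}\equiv\tr(M_q^{-1}M')\equiv-u^{-1}\tr(M^{-1}UV)\pmod{\pi^{-m}\OO}.$$
Modulo $\pi$, the matrix $M'$ induces the Bockstein map, which is cup product with $\partial\Psi$. This homomorphism is ramified at $q$, so $V$ is a non-zero multiple of $x\mapsto x(\Fr_q)$. The matrix $U$ is the boundary map of the localization sequence. By Artin--Verdier duality \cite[II.3]{Mi}, its transpose is a non-zero multiple of $y\mapsto y(\Fr_q)$. Therefore $\val\theta'_{K'}\geq\mu(K')-1$, with equality if and only if
\begin{equation}\label{pairing}
\sum_{i:\,m_i=m}\langle x_i(\Fr_q),y_i(\Fr_q)\rangle\neq0 .
\end{equation}

Let $F_0=F_\xi\widetilde K\widetilde K_1\cdots\widetilde K_j$, which has degree prime to $p$ over $F$. Let $F_1'/F_0$ be generated by $\mu_{p^N}$, by $\mathcal E^{1/p^N}$ and by the fields cut out by the $\Sha(K_i)$. Let $F_1$ be obtained by adjoining also the field of $\psi_0$. As $F_1'/F$ is unramified at $q_0$, some $\sigma_1\in\Gal(F_1/F_1')$ has $\psi_0(\sigma_1)\neq1$.

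Let $F_2/F_0$ be cut out by the classes $x_i$ and $y_i$ of $K$. Under $G_{F_\xi}$, the composition factors of $\Gal(F_2/F_0)$ are all $\rho_K$. Those of $\Gal(F_1/F_0)$ are trivial or ramified at $v$. Hence $F_1\cap F_2=F_0$.

Complex conjugation splits $\Gal(F_2/F_0)$ as $I_x\times I_y\subset(\xi\otimes\rho_K)^a\times(\xi^*\otimes\rho_K)^a$. The $x_i$ remain independent over $F_0$ and $\rho_K$ is absolutely irreducible, so $I_x$ spans the first factor over $\F$. Likewise $I_y$ spans the second. So \eqref{pairing} holds for $K$ at some $\sigma_2\in\Gal(F_2/F_0)$. By Chebotarev's theorem, infinitely many $q$ have Frobenius $(\sigma_1,\sigma_2)$, and these have the required properties.
\end{proof}

\section{A modular generating series}

\subsection*{Notation}
In this section, $\chi$ is any even Hecke character of $F$ of finite order, and $\lambda=\chi|\cdot|^{1-k}$ on $\A_F^\times$. Thus $\lambda(\varpi)=\chi(w)Nw^{k-1}$ at an unramified place $w$.

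For a rational quadratic space $(W,Q)$, the Weil representation is a right action of $\Mp_2(\Z)$ on $\Sc(W\otimes\A)$. The two standard generators act by multiplication by $e(Q)$ and, up to a root of unity, by Fourier transform. At an odd prime $r$ it comes from an action of $\SL_2(\Z_r)$. A map $\varphi\mapsto H(\varphi)$ to functions on the upper half-plane is \emph{equivariant of weight $\kappa$} if $H(\varphi)|_\kappa\gamma=H(\varphi|\gamma)$.

We use two classical examples. The theta series $\sum_{a\in F}\varphi(a)\ee(\frac12\Tr(a^2)\tau)$ is equivariant of weight $d/2$. Next, let $K/F$ be totally real and let $\varphi\in\Sc(\A_K^2)$, with quadratic form $\Tr(yy')$. Put
$$O(\varphi,\nu)=\int_{\A_K^\times}\varphi(y,\nu/y)\lambda(Ny)\,d^\times y,\qquad Z(\varphi)=\int_{\A_K^\times}\varphi(y,0)\lambda(Ny)|y|^s\,d^\times y\Big|_{s=0}.$$
Then
\begin{equation}\label{eis}
2^{-[K:\Q]}Z(\varphi)+\sum_{\nu\gg0}O(\varphi,\nu)\,\ee(\Tr(\nu)\tau)
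\end{equation}
is equivariant of weight $k[K:\Q]$. Indeed, it is the Fourier expansion, restricted to the diagonal, of Hecke's convergent Eisenstein series attached to the partial Fourier transform of $\varphi$ (see \cite[\S6]{DRi}). We use the same symbols $O$ and $Z$ for the local integrals.

\subsection{Jacquet--Rallis spaces}

Let $X_n$ be the $F$-space of triples $x=(A,b,c)$ made of an $n\times n$ matrix, a column and a row. The group $G=\GL_n$ acts by $gx=(gAg^{-1},gb,cg^{-1})$ and preserves
$$Q_1(x)=\tfrac12\tr A^2,\qquad Q_2(x)=cb.$$
Their traces to $\Q$ give two Weil representations $|_1$ and $|_2$ on $\Sc(X_n(\A_F))$. These commute with each other and with $G(\A_F)$.

Let $\delta(x)=\det(b,Ab,\dots,A^{n-1}b)$. We call $x$ \emph{regular} if the matrix $(cA^{i+j}b)_{0\leq i,j<n}$ is invertible, and \emph{positive} if $x$ is $F$-rational and this matrix is totally positive definite. Regular orbits are closed and have trivial stabilizers. With $G(O_w)$ of volume $1$, put
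$$O(\phi,x)=\int_{G(\A_F)}\phi(gx)\lambda(\delta(gx))\,dg,\qquad \Phi_n(\phi)=\sum_{x}O(\phi,x)\,\ee\big(\Tr Q_1(x)\tau_1+\Tr Q_2(x)\tau_2\big),$$
where $x$ runs over the positive orbits. The invariants of the orbits which contribute lie in a lattice and are bounded polynomially by the two exponents. Each $O(\phi,x)$ is a sum over polynomially many lattices. So the series converges.

We decompose $\Phi_n$ in two ways. Both constructions also make sense locally.

\emph{By characteristic polynomial.} For $f$ monic and separable of degree $n$, let $K_f=F[\alpha]$ be $F[X]/(f)$, and let $A_f$ be multiplication by $\alpha$. Identify columns with $K_f$ by the basis $(\alpha^i)$, and rows with $K_f$ by the trace. The regular orbits above $f$ are those of the $(A_f,1,\nu)$ with $\nu\in K_f^\times$. The positive orbits are exactly those with $f$ separable and totally real and $\nu\gg0$.

The conjugacy class of $A_f$ is closed. So we may choose $\beta\in C_c^\infty(G(\A_F))$ with $\int_{\A_{K_f}^\times}\beta(gy)d^\times y=1$ whenever $gA_fg^{-1}$ occurs in the support of $\phi$. Put
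$$\varphi_f(y,y')=\int\beta(g)\lambda(\det g)\,\phi(g(A_f,y,y'))\,dg .$$
Then $O(\phi,(A_f,1,\nu))=O(\varphi_f,\nu)$, and $\phi\mapsto\varphi_f$ intertwines $|_2$ with the Weil representation on $K_f^2$.

\emph{By slices.} Fix $m\neq0$. Every orbit with $cb=m$ contains a point
$$x=\left(\begin{pmatrix}a&c'\\b'&A'\end{pmatrix},e_1,me_1^*\right),$$
with $x'=(A',b',c')\in X_{n-1}$ unique up to $\GL_{n-1}$. We have $\delta(x)=\delta(x')$ and
\begin{equation}\label{slice}
Q_1(x)=\tfrac12a^2+Q_1(x')+Q_2(x').
\end{equation}
The point $x$ is regular if and only if $x'$ is. It is positive if and only if $m\gg0$ and $x'$ is positive. A cut-off function for $\GL_{n-1}$ gives as above a Schwartz function $\phi_m(a,x')$ with $O(\phi,x)=O(\phi_m(a,\cdot),x')$. By \eqref{slice}, the map $\phi\mapsto\phi_m$ intertwines $|_1$ with the diagonal action of three Weil representations.

Put $\kappa_n=d(n+kn(n-1))/2$. We give $\tau_1$ the weight $\kappa_n$ and $\tau_2$ the weight $dnk$.

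\begin{prop}\label{twovar}
Let $P$ be a set of more than $n$ odd primes, let $\phi=\phi^P\otimes\bigotimes_{r\in P}\phi_r$, and let $i\in\{1,2\}$. Let $\gamma\in\Mp_2(\Z)$ satisfy $\phi_r|_i\gamma=\phi_r$ for all $r\in P$. If every $\phi_r$ has regular support, then $\gamma$, acting on $\tau_i$, sends $\Phi_n(\phi)$ to $\Phi_n(\phi|_i\gamma)$. For $i=1$ it is enough that the points of the supports with $cb$ invertible be regular.
\end{prop}

\begin{proof}
Let $i=2$. The part of $\Phi_n$ attached to $f$ is a sum of products of series \eqref{eis}, one for each field factor of $K_f$. Their constant terms vanish, before and after applying $\gamma$, because at $r\in P$ the function $\varphi_f$ is supported on pairs of invertible elements. The claim follows.

For $i=1$ we use induction on $n$, the case $n=0$ being trivial. Fix $m\gg0$. By \eqref{slice}, the part of $\Phi_n$ with $cb=m$ is a finite sum of products of a theta series and a series $\Phi_{n-1}(\phi')(\tau_1,\tau_1)$, where $\phi'$ has regular support at each $r\in P$. Suppose that $\gamma$ is very close to $1$ at all primes of $P$ but one. Then the induction hypothesis applies, for both actions and with that prime removed from $P$, and gives the claim for this part. By strong approximation, any $\gamma$ as in the statement is a product of $\#P$ such elements, each of which fixes every $\phi_r$.
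\end{proof}

\subsection{The constant term}

Write $Q(f)=\Tr Q_1(A_f)$. For $f$ irreducible and totally real, put
$$Z(\phi,f)=Z(\varphi_f)=\int_{G(\A_F)}\phi(g(A_f,1,0))\lambda(\det g)|\det g|^s\,dg\Big|_{s=0}.$$

\begin{thm}\label{modular}
Let $P$ and $\phi$ be as above, but assume instead that the matrices in the support of each $\phi_r$ have irreducible characteristic polynomial at every place above $r$. Then
$$\Theta(\phi)=\sum_{f}Z(\phi,f)\,\ee(Q(f)\tau)$$
is a modular form of weight $\kappa_n$. Moreover $\Theta(\phi)|\gamma=\Theta(\phi|_1\gamma)$ whenever $\gamma$ fixes the $\phi_r$.
\end{thm}

\begin{proof}
If $A$ is irreducible and $cb\neq0$, then $x$ is regular. So Proposition \ref{twovar} applies with $i=1$. By \eqref{eis}, every $\tau_1$-coefficient of $2^{-dn}\Theta(\phi)+\Phi_n(\phi)$ is a modular form in $\tau_2$ of weight $dnk$. Its level can be taken to be the same for all coefficients and for all the $\phi|_1\gamma$. This space of forms is finite-dimensional and contains no non-zero constant. On it, the constant term is therefore a fixed finite combination of the other coefficients. So $\Theta$ is a fixed finite combination of $\tau_2$-coefficients of $\Phi_n$. This gives the transformation law and the polynomial growth of the coefficients.
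\end{proof}

\subsection{Local factors}

Let $Z_w(\phi_w,f)$ be the local integral, and let $Z_w^*=Z_w/L_w(1-k,\chi|_{K_f})$. When $\lambda_w$ is unramified, we identify a $G(O_w)$-invariant function $\phi(A)$ with $\phi(A)1_{O_w^n}(b)1_{O_w^n}(c)$. The \emph{basic function} $\phi^\circ$ is the indicator of $M_n(O_w)$. The next lemma is in the spirit of \cite{Yu}.

\begin{lem}\label{factor}
Let $\phi(A)$ be $\OO$-valued and $G(O_w)$-invariant. Let $\Pi$ be the group generated by uniformizers of the factors of $K_f\otimes F_w$. Then $Z^*_w(\phi,f)$ is a Laurent polynomial over $\OO$ in $\lambda(\varpi)$. Its value at $\lambda(\varpi)=1$ is $\sum\phi(\alpha|L)$, summed over the lattices $L\subset K_f\otimes F_w$ modulo $\Pi$. If $\phi$ is supported on $M_n(O_w)$, and $f$ is integral with separable reduction, then $Z_w^*(\phi,f)=\phi(A_f)$.
\end{lem}

\begin{proof}
We have $Z_w=\sum_{L\ni1}\phi(\alpha|L)\lambda(\det g)$, where $L=g^{-1}O_w^n$. Only finitely many $\Pi$-orbits contribute. The orbit of $L$ contributes $\phi(\alpha|L)\lambda(\det g)\sum_{y\in\Pi\cap L}\lambda(Ny)$. The exponents of $y\in\Pi\cap L$ are bounded below. Membership in $L$ does not depend on a given exponent once it is large, and it holds when all are large. So the last sum, divided by the Euler factor, is a Laurent polynomial with value $1$ at $1$. In the final case, only the orbit of the maximal order contributes.
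\end{proof}

Let $v$ be a place of degree one above an odd prime $r$ unramified in $F$. Let $\eta_0$ be the indicator of the matrices $A$ such that $rA$ is integral and reduces to a nilpotent matrix of rank one. Put $\eta_j=e(jQ_1)\eta_0$ for $j\in\F_r$, and let $\eta_\infty$ be the Fourier transform of $\eta_0$. It is supported on $M_n(O_v)$.

\begin{lem}\label{nilpotent}
\begin{enumerate}
\item[(i)] The group $\SL_2(\Z_r)$ permutes the $\eta_j$ as it permutes $\mathbf P^1(\F_r)$.
\item[(ii)] Let $f$ be separable and occur in the support of $\eta_0$. Then $rf$ is integral. If $f$ is not integral, then $K_f$ is ramified at $v$. No integral $f$ occurs in the support of $\eta_i-\eta_j$ for $i,j\neq\infty$.
\item[(iii)] Assume $r\equiv\lambda(\varpi)\equiv1\pmod\pi$. If $f$ is integral with separable reduction of type $(2,1,\dots,1)$, then $Z_v^*(\eta_0-\eta_\infty,f)\equiv4\pmod\pi$.
\end{enumerate}
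\end{lem}

\begin{proof}
The function $\eta_\infty$ is invariant under scaling by units. The form $Q_1$ is integral on its support, and $rQ_1$ is integral on the support of $\eta_0$. So $\eta_\infty$ is fixed by the Iwahori subgroup, which gives (i).

In (ii), $rf$ is integral because the polar part of $A$ has rank one, and the trace is integral. If $f$ is not integral, it thus has a root of valuation $-1/j$ with $j\geq2$. If $f$ is integral then so is $Q_1$, and $\eta_i=\eta_j$ there.

For (iii), sum over the nilpotent matrices of rank one according to their image. As $A_f$ has $n-2$ eigenlines modulo $r$,
$$\eta_\infty(A_f)=(n-2)r^{n-1}-\frac{r^n-1}{r-1}\equiv-2 .$$
For $\eta_0$, we count lattices as in Lemma \ref{factor}. Modulo $p$ we need only count those fixed by the $p$-group $\mu_p(K_f\otimes F_v)$. These are the lattices which split along the factors of $K_f\otimes F_v$. Their component in the quadratic factor must be one of the $r+1\equiv2$ neighbours of the maximal order.
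\end{proof}

\subsection{Sturm's bound on average}

For a non-zero modular form $h$, let $\val h$ be the least valuation of a coefficient. Let $\ord h$ be the least exponent at which it is attained.

\begin{lem}\label{sturm}
Let $h\neq0$ have weight $\kappa_n$ and level $\Gamma(N_0M)$, where $4p\mid N_0$ and $(M,N_0)=1$. Then $\val(h|\gamma)=\val h$ for $\gamma\in\Gamma(N_0)$, and the average of $\ord(h|\gamma)$ over $\Gamma(N_0)/\Gamma(N_0M)$ is at most $B=\kappa_nN_0^3$.
\end{lem}

\begin{proof}
The first claim is the $q$-expansion principle \cite[VII.3.12]{DRa} applied to $h^2$. Normalize $\val h=0$. The product of the $h^2|\gamma$ has level $\Gamma(N_0)$ and is non-zero modulo $\pi$. Sturm's theorem \cite{St} bounds its order by its weight times $[\SL_2(\Z):\Gamma(N_0)]/12$.
\end{proof}

\section{A congruence between orbital integrals}

\subsection*{Notation}
We return to the character $\chi$ of Section 1. Let $q$ be a Kolyvagin place above a large prime $\ell$ unramified in $F$. We work over $F_q$ with two characters: the unramified character $\lambda^0$ with $\lambda^0(\varpi)=z$, and $\lambda=\lambda^0\Psi$. Integrals for $\lambda^0$ carry a superscript $0$. Those for $\lambda$, and their test functions, have values in $E[\Delta]$.

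We write $a\approx a^0$ if $a^0\in\OO$ and $a-a^0\in\sum_{i=1}^C(t/u)^i\Lambda$. Here $C$ is bounded in terms of $n$. Each operation below increases $C$ by a bounded amount, and boundedly many are composed. Sums and $\OO$-multiples do not increase $C$.

Note that $Z_q^{0*}=\PP_{K_f}Z^0_q$. All orbital integrals of $\phi^\circ$ against a ramified character vanish. Nevertheless, $\phi^\circ$ has a ramified substitute.

\begin{thm}\label{local}
There is $\widetilde\phi\in\Sc(X_n(F_q))\otimes E[\Delta]$ such that, for all $\gamma\in\SL_2(\Z_\ell)$ and all separable $f$,
$$\PP_{K_f}\,Z_q(\widetilde\phi|_1\gamma,f)\approx Z_q^{0*}(\phi^\circ,f).$$
\end{thm}

We say that $\phi$ and $\phi^0$ \emph{match} if $O(\phi,x)\approx O^0(\phi^0,x)$ for all regular $x$. We use the same word for functions on $L^2$, where $L$ is an \'etale algebra.

\subsection{Rank one}

\begin{lem}\label{rankone}
Let $L/F_q$ be a field of degree at most $n$, and let $z_L=z^{f(L/F_q)}$. If $\varphi$ and $\varphi^0$ on $L^2$ match, then so do their Fourier transforms, and $(1-z_L)Z(\varphi)\approx(1-z_L)Z^0(\varphi^0)$.
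\end{lem}

\begin{proof}
We compose all characters with the norm. As $p>n$, the character $\Psi$ maps $O_L^\times$ onto $\Delta$, so we can choose a uniformizer $\varpi$ with $\Psi(\varpi)=1$.

The function $O(\varphi,\cdot)$ lies in the Kirillov model of an irreducible principal series. It determines $O(\widehat\varphi,\cdot)$, which we denote by $\mathcal HO(\varphi,\cdot)$, and near $0$ it equals $Z(\varphi)$ plus a multiple of $\lambda$ (see \cite[\S3]{JL}). For $h\in\Sc(L)$, the functions
\begin{equation}\label{explicit}
1_{O_L^\times}(y)\Psi(y)^{-1}h(yy')\qquad\text{and}\qquad1_{O_L}(y)1_{O_L^\times}(y')\Psi(y')
\end{equation}
have orbital integrals $h$ and $\lambda1_{O_L}$. They transform by $\Psi^{-1}$ under $O_L^\times$, and so do their Fourier transforms. The orbital integrals of the latter are thus finite sums of values multiplied by powers of $z$. Hence $\mathcal H(\lambda1_{O_L})$ is $\Lambda$-valued, and so is $\mathcal Hh$ when $h$ is. Their augmentations are given by $\mathcal H^0$.

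Put $W=1_{O_L}(1-\lambda)/(1-z_L)$, and define $W^0$ likewise. The function $W^0$ is the orbital integral of $1_{O_L}\otimes1_{\varpi O_L}$, so $W^0$ and $\mathcal H^0W^0$ are $\OO$-valued. Since $1-z_L$ is a unit times $u$, we get $W\approx W^0$ and $\mathcal HW\approx\mathcal H^0W^0$.

Now write $O(\varphi,\cdot)=h+bW$ and $O^0(\varphi^0,\cdot)=h^0+b^0W^0$. For large $j$ we have $b=z_L^{-j}(O(\varphi,\varpi^{j+1})-O(\varphi,\varpi^j))$, and similarly for $b^0$. So $b\approx b^0$, and then $h\approx h^0$. The first claim follows by linearity. The second follows from $(1-z_L)Z(\varphi)=(1-z_L)h(0)+b$.
\end{proof}

\subsection{Fourier transforms}

The induction in the next lemma follows Zhang's proof that transfer commutes with Fourier transform \cite{Z1}.

\begin{lem}\label{fourier}
If $\phi$ and $\phi^0$ on $X_n(F_q)$ match, then so do their Fourier transforms in $(b,c)$, and so do their Fourier transforms in $A$. Moreover $\PP_{K_f}Z_q(\phi,f)\approx\PP_{K_f}Z_q^0(\phi^0,f)$ for all separable $f$.
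\end{lem}

\begin{proof}
Orbital integrals are locally constant on the regular set, so matching may be tested on a dense subset.

For the transform in $(b,c)$, test where $f$ is separable. The functions $\varphi_f$ and $\varphi_f^0$ match. Apply Lemma \ref{rankone} to the field factors of $K_f$ one after another, keeping the other components of $\nu$ fixed. The same argument proves the last claim.

For the transform in $A$, test where $cb=m\neq0$. The functions $\phi_m(a,\cdot)$ and $\phi^0_m(a,\cdot)$ match for every $a$. By \eqref{slice}, the transform in $A$ becomes the composite of the two transforms on $X_{n-1}$ and the transform in $a$. The first two preserve matching by induction. The last takes $\OO$-linear combinations, because $\ell\neq p$.
\end{proof}

\subsection{The basic function}

Let $\F_q$ be the residue field at $q$. For a regular semisimple class $\mathcal C\subset M_n(\F_q)$, put $\mathcal F_{\mathcal C}(X)=\sum_{Y\in\mathcal C}e(\tr(XY)/\varpi)$.

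\begin{lem}\label{green}
On the set of matrices with a given characteristic polynomial, the constant $1$ is an $\OO$-linear combination of the $\mathcal F_{\mathcal C}$.
\end{lem}

\begin{proof}
Let $X_s$ be semisimple with this polynomial, and let $H$ be its centralizer. Let $\mathfrak t$ be a Cartan subalgebra containing $X_s$. Let $\mathcal C$ be the class of a regular $Y\in\mathfrak t$. For $X$ with semisimple part $X_s$, the formula of Springer and Kazhdan \cite{Sp,Ka} reads
$$\mathcal F_{\mathcal C}(X)=\pm Nq^{n(n-1)/2}\sum_{X'}e(\tr(X'Y)/\varpi)\,\mathcal Q_{X'}(X).$$
Here $X'$ runs over the at most $n!$ conjugates of $X_s$ in $\mathfrak t$. The sign and the integers $\mathcal Q_{X'}(X)$ do not depend on $Y$, and $\mathcal Q_{X_s}(X)$ is the Green function $\mathcal Q^H_{\mathfrak t}(X-X_s)$.

A non-zero $\F$-combination of $j$ characters of a finite abelian group is non-zero on at least $1/j$ of the group, since $j$ of its translates span all the others. As $\ell$ is large, the characters of $Y$ above are thus independent modulo $\pi$ on the regular elements. So an $\OO$-combination of the $\mathcal F_{\mathcal C}$ isolates $\mathcal Q^H_{\mathfrak t}$. The average of these Green functions over the Weyl group of $H$ is $1$ \cite[7.14]{DL}. The order of that group divides $n!$, which is prime to $p$.
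\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $\phi^0_{\mathcal C}$ be the indicator of the $A$ such that $\varpi A$ is integral with reduction in $\mathcal C$. We first find a function matching it. Lift an element of $\mathcal C$ to $Y$. Then $R=O_q[Y]$ is the maximal order of an unramified algebra, and we identify $O_q^n$ and its dual with $R$. The matrices in the support are the $g\varpi^{-1}Y'g^{-1}$, where $Y'\in Y+\varpi R$ is unique and $g\in G(O_q)$ is unique modulo $R^\times$.

On each field factor $L$ of $R\otimes F_q$, the indicator of $O_L^2$ has orbital integral $1_{O_L}+z_LW^0$. Take the combination of the functions \eqref{explicit} with orbital integral $1_{O_L}+z_LW$, and let $\varphi$ be the product over $L$ of these combinations. The formula
$$\phi_{\mathcal C}(g(\varpi^{-1}Y',y,y'))=\Psi(\det g)^{-1}\varphi(y,y')\qquad(g\in G(O_q))$$
is consistent, and we extend it by zero. At $x=(\varpi^{-1}Y',1,\nu)$, its orbital integral is $\lambda(\delta(x))O(\varphi,\nu)$. So $\phi_{\mathcal C}$ matches $\phi_{\mathcal C}^0$.

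The Fourier transform of $\phi^0_{\mathcal C}$ in $A$ is $\mathcal F_{\mathcal C}\cdot\phi^\circ$. Matching is preserved under multiplication by locally constant $\OO$-valued functions of the characteristic polynomial. Lemmas \ref{fourier} and \ref{green} thus give a function $\widetilde\phi$ matching $\phi^\circ$. Every $\gamma\in\SL_2(\Z_\ell)$ is a product of four elementary matrices, so $\widetilde\phi|_1\gamma$ matches $\phi^\circ|_1\gamma=\phi^\circ$. We conclude by the last claim of Lemma \ref{fourier}.
\end{proof}

\section{Proof of the main theorem}

\subsection{The test functions}\label{test}

Fix $K\in\KK$ and write $K=K_{f_0}$. Let $\Sigma$ be the set of all places above a finite set of rational primes. We take it to contain $S$, the places of $\LL$, the places above $2$ or ramified over $\Q$, and those where $f_0$ fails to be integral with separable reduction.

For $w\in\Sigma$, choose a compact open neighbourhood $\mathcal U_w$ of $f_0$ on which $f$ is separable and $K_f\otimes F_w$ is constant. Let $\mathcal U$ be the set of totally real $f$ lying in every $\mathcal U_w$. Then $K_f\in\KK$ for $f\in\mathcal U$. There are finitely many totally real $f$ with bounded denominators and bounded $Q(f)$. So after shrinking one $\mathcal U_w$ we may assume:
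\begin{equation}\label{isolated}
f_0\text{ is the only }f\in\mathcal U\text{ which is integral outside }\Sigma\text{ and has }Q(f)=Q(f_0).
\end{equation}

For $w\in\Sigma$, let $\phi_w(A,b,c)$ be $\lambda(\det g)^{-1}$ if $c$ is integral and $(A,b)=g(A_f,1)$ with $g\in G(O_w)$ and $f\in\mathcal U_w$. Let it be $0$ otherwise. Then $Z_w(\phi_w,\cdot)=1_{\mathcal U_w}$. If $w\notin S$, we multiply $\phi_w$ by the constant $L_w(1-k,\chi|_K)$. By \S\ref{reductions}, Theorem \ref{modular} applies. So for any $\phi=\bigotimes_{w\notin\Sigma}\phi_w$, dividing $\Theta$ by $L_S(1-k,\chi)$ gives a modular form
\begin{equation}\label{H}
H(\phi)=\sum_{f\in\mathcal U}\theta_{K_f}\,c(\phi,f)\,\ee(Q(f)\tau),\qquad c(\phi,f)=\prod_{w\notin\Sigma}Z_w^*(\phi_w,f).
\end{equation}
We only display the components of $\phi$ which are not basic. There is a multiple $N_0$ of $4p$, supported under $\Sigma$, such that $H(\phi)|\gamma=H(\phi|_1\gamma)$ for all $\gamma\in\Gamma(N_0)$, suitably lifted. The same $N_0$ serves for all the characters $\chi\Psi$ with $q\notin\Sigma$, since these only change the $\phi_w$, $w\in\Sigma$, by scalars. Let $B$ be as in Lemma \ref{sturm}, and put $B'=\max(2B,Q(f_0))$.

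Let $\mathcal V$ be the set of places $v\notin\Sigma$ of degree one which split in $F_\xi$ and have type $(2,1,\dots,1)$ in $K$. It has positive density, and Lemma \ref{nilpotent} (iii) applies to $f_0$ at each $v\in\mathcal V$. Let $\mathcal U(v)$ be the finite set of $f\in\mathcal U$ with $Q(f)\leq B'$ which are integral outside $\Sigma\cup\{v\}$, are not integral at $v$, and occur in the support of $\eta_0$. For such $f$, the field $K_f$ is ramified at $v$.

\subsection{Existence of a good field}

\begin{prop}\label{exists}
The set $\KK$ contains a good field.
\end{prop}

\begin{proof}
Suppose not. Choose $K\in\KK$ with $\mu=\mu(K)$ minimal. Every $K'\in\KK$ has $m(K')\geq1$, so
\begin{equation}\label{bound}
\val\theta_{K'}\geq\mu+1\qquad(K'\in\KK).
\end{equation}
Make the choices of \S\ref{test} for $K$, and fix $v\in\mathcal V$ above a prime $r$. Take $N$ large. By Proposition \ref{kolyvagin}, there is a Kolyvagin place $q$ of level $N$, above a large prime $\ell$, such that
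\begin{equation}\label{choice}
\val\theta'_K=\mu-1,\qquad\val\theta'_{K_f}\geq\mu\quad(f\in\mathcal U(v)).
\end{equation}

Repeat the construction of \eqref{H} for $\chi\Psi$, with $S\cup q$ in place of $S$. At $v$ use a difference $\eta$ of two of the $\eta_j$, and at $q$ use $\widetilde\phi|_1\gamma$ with $\gamma\in\SL_2(\Z_\ell)$. Multiply by $u$ and apply $\partial$. We get a modular form $h(\eta,\gamma)$. By Theorem \ref{local} and Lemma \ref{factor}, the term of $f$ in it is
$$\partial\Big(\frac{u\,\widetilde\theta_{K_f}}{\PP_{K_f}}\,\widetilde c\Big),\qquad\text{where }\widetilde c\approx c(\eta,f).$$
The first factor has augmentation $\theta_{K_f}$, and $\partial\widetilde c\in u^{-1}\OO$. The Leibniz rule holds here modulo $p^N\pi^{-n-C}$, and $N$ is large. So \eqref{bound} gives
\begin{equation}\label{lowering}
h(\eta,\gamma)\equiv\sum_{f\in\mathcal U}\theta'_{K_f}\,c(\eta,f)\,\ee(Q(f)\tau)\pmod{\pi^{\mu}}.
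\end{equation}
The right-hand side does not depend on $\gamma$.

Let $h=h(\eta_0-\eta_\infty,1)$. By \eqref{isolated}, \eqref{choice} and Lemma \ref{nilpotent} (iii), its coefficient at $Q(f_0)$ has valuation $\mu-1$. Hence every translate of $h$ by $\Gamma(N_0)$ has valuation less than $\mu$.

By Lemma \ref{nilpotent} (i), a proportion $\frac{r-1}{r+1}\geq\frac12$ of these translates have the form $h(\eta_i-\eta_j,\gamma)$ with $i,j\neq\infty$. For them, only $f\in\mathcal U(v)$ contribute to \eqref{lowering} up to the exponent $2B$. By \eqref{choice}, their coefficients in this range are divisible by $\pi^\mu$. So their order exceeds $2B$, which contradicts Lemma \ref{sturm}.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem \ref{general}]
Make the choices of \S\ref{test} for a good field $K$. We claim that for every $v\in\mathcal V$, some $f\in\mathcal U(v)$ has $K_f$ good. Suppose not. Then $h=H(\eta_0-\eta_\infty)$ has integral coefficients, and its coefficient at $Q(f_0)$ is a unit. At least half of its translates are of the form $H(\eta_i-\eta_j)$ with $i,j\neq\infty$, and these vanish modulo $\pi$ up to the exponent $2B$. This again contradicts Lemma \ref{sturm}.

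Let $f\in\mathcal U(v)$ and $r=Nv$. The roots of $f$ are bounded at the infinite places, and its denominators are bounded on $\Sigma$, independently of $v$. At $v$, the integral binary form attached to $rf$ defines an order of discriminant $r^{2n-2}\mathrm{disc}(f)$. Hence $D_{K_f}\ll r^{2n-2}$.

There are $\gg Y/\log Y$ places $v\in\mathcal V$ with $Y\leq Nv\leq2Y$. Each one ramifies in a good field of discriminant $\ll Y^{2n-2}$. For large $Y$, such a field is ramified at no more than $2n-2$ of them. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\xi=1$. The hypothesis on $\LL$ is then admissibility. The $p$-part of the ray class group of $K$ modulo $\mathfrak m$ is the direct sum of that of $F$ and the kernel of the norm. A character of order $p$ of this kernel gives a non-zero class in $H^1_S(K/F,\F)$. So every good field lies in $\mathcal D$.
\end{proof}

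\section{Proofs of Theorem \ref{cubic} and Corollary \ref{corCM}}

\begin{proof}[Proof of Theorem \ref{cubic}]
Make the choices of \S\ref{test} for a good cubic field $K$. Suppose that $\sum D_{K'}^{-\sigma}$, taken over the good fields $K'$, converges for some $\sigma<\frac12$. Fix a prime $s\geq11$ in $\mathcal V$. Implied constants are independent of $s$ unless indicated.

Let $r$ be a large prime split in $K$. Let $Y$ run over idempotent lifts to $\Z_r$ of the idempotents of rank one in $M_3(\F_r)$, one lift for each. Put
$$\epsilon_{i,j}(A)=\sum_Y1_{M_3(\Z_r)}(A-iY/r)\,e(j\tr(YA)/r).$$
Checking on generators, we see that $\SL_2(\Z)$ permutes these functions, up to roots of unity, as it permutes the vectors $(i,j)\in\F_r^2$.

For $j\neq0$ and $f$ separable modulo $r$, we have $\epsilon_{0,j}(A_f)=r^2\sum e(j\rho/r)$, summed over the roots $\rho$ of $f$ in $\F_r$. Consider the coefficient at $Q(f_0)$ of
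$$h=H((\eta_0-\eta_\infty)_s\otimes\epsilon_{0,j}).$$
It involves a finite set of $f$ which is independent of $r$, and for large $r$ their roots modulo $r$ are distinct. As a function of $j$, it is thus a combination of $O_s(1)$ distinct characters, and those coming from $f_0$ have unit coefficient. As in Lemma \ref{green}, it is a unit for some $j\neq0$, which we fix.

By Lemma \ref{sturm}, at least three quarters of the translates of $h$ have order at most $4B$. At most a quarter involve $\eta_\infty$ or have $i=0$. So for $\gg r$ values of $i$, there is $f\in\mathcal U$ with $K_f$ good and ramified at $s$, with $Q(f)\leq4B$, and with trace congruent to $i/r$ modulo $\Z_r$. A root $\alpha$ of $f$ has bounded conjugates and lies in $(c\,\mathfrak s\mathfrak r)^{-1}$. Here $c$ is a fixed integer, and $\mathfrak s$ and $\mathfrak r$ are primes of norms $s$ and $r$. Let $r$ run over the $\pi_K(R)\gg R/\log R$ split primes in $[R,2R]$. We obtain $\gg R\,\pi_K(R)$ pairs $(r,\alpha)$. We now bound the number of pairs in a given field $K'$, of discriminant $D$.

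Suppose $D\leq\sqrt R$. Multiply a shortest vector of $(c\,\mathfrak s\mathfrak r)^{-1}$ by a reduced basis of $O_{K'}$. This gives three independent vectors of length $\ll D^{2/3}R^{-1/3}\leq1$. So there are $\ll sR/\sqrt D$ elements $\alpha$ for each $r$.

For any $D$, we claim that there are $\ll_sR^2/\sqrt D$ pairs in all. The integer $\beta=csr\alpha$ has size $\ll_sR$. Its characteristic polynomial modulo $r$ has a double root at $0$ and a simple root, and $r$ divides the index of $\Z[\beta]$. So the class of $\beta$ in $O_{K'}/\Z$ determines $(r,\alpha)$ up to $O_s(1)$ choices. If the classes that occur span a lattice of rank two, there are $\ll_s R^2/\sqrt D$ of them. Otherwise they are multiples, prime to $r$, of one class $\beta_0$, and $r$ divides the index of $\Z[\beta_0]$. Then $R^2D\ll|\beta_0|^6\ll_sR^4|\beta_0|^2$. So the number of multiples is $\ll_sR/|\beta_0|\ll_sR^2/\sqrt D$, as claimed.

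By our assumption, the fields with $D>\sqrt R$ account for only $o(R^2/\log R)$ pairs. Letting $R\to\infty$, we find
$$\sum_{K'\text{ good},\ s\mid D_{K'}}D_{K'}^{-1/2}\gg\frac1s .$$
Now sum over $s\in\mathcal V$. The right-hand side diverges. The left-hand side converges, because $D$ has $O(\log D)$ prime factors. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corCM}]
Choose a CM quadratic extension $M_0/F$, with character $\epsilon$, in which no place above $p$ splits. Let $S$ consist of the places above $p$ and those ramified in $M_0$. Take $n=2$, $\xi=\epsilon\omega$ and $L_v=F_v^2$ for $v\in S$. Then $\xi^*=\epsilon$ is non-trivial at each $v\in S$, so $\LL$ is admissible.

Let $K$ be good, and let $M$ be the third quadratic extension of $F$ in $KM_0$. Then $M$ is CM and $D_M\ll D_K$. A character of order $p$ of the minus class group of $M$ gives a non-zero, everywhere unramified class in $H^1_S(K/F,\epsilon)$. This class is locally trivial on $S$, because $\epsilon$ has no local invariants there. So it lies in $\Sha(K)=0$. Thus $p\nmid h(M)/h(F)$, and Theorem \ref{general} gives the bound.
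\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} O. Beckwith, \emph{Indivisibility of class numbers of imaginary quadratic fields}, Res. Math. Sci. 4 (2017).
\bibitem{BP} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. 170 (2021).
\bibitem{Bh} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005).
\bibitem{Br} J. H. Bruinier, \emph{Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms}, Duke Math. J. 98 (1999).
\bibitem{By} D. Byeon, \emph{Indivisibility of class numbers and Iwasawa $\lambda$-invariants of real quadratic fields}, Compositio Math. 126 (2001).
\bibitem{Co} H. Cohen, \emph{Sums involving the values at negative integers of $L$-functions of quadratic characters}, Math. Ann. 217 (1975).
\bibitem{CM} H. Cohen and J. Martinet, \emph{\'Etude heuristique des groupes de classes des corps de nombres}, J. Reine Angew. Math. 404 (1990).
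\bibitem{DL} P. Deligne and G. Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem{DRa} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349, 1973.
\bibitem{DRi} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
\bibitem{Gr} B. Gross, \emph{On the values of abelian $L$-functions at $s=0$}, J. Fac. Sci. Univ. Tokyo 35 (1988).
\bibitem{Ha} P. Hartung, \emph{Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory 6 (1974).
\bibitem{HSV} W. Ho, A. Shankar and I. Varma, \emph{Odd degree number fields with odd class number}, Duke Math. J. 167 (2018).
\bibitem{Ho} T. Ho\`ang, \emph{Relative class numbers of CM extensions: valuation bounds and indivisibility}, arXiv:2611.36495.
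\bibitem{JL} H. Jacquet and R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, 1970.
\bibitem{JN} H. Johnston and A. Nickel, \emph{An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications}, arXiv:2010.03186.
\bibitem{Ka} D. Kazhdan, \emph{Proof of Springer's hypothesis}, Israel J. Math. 28 (1977).
\bibitem{KO} W. Kohnen and K. Ono, \emph{Indivisibility of class numbers of imaginary quadratic fields and orders of Tate--Shafarevich groups of elliptic curves with complex multiplication}, Invent. Math. 135 (1999).
\bibitem{Ko} V. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift II, Birkh\"auser, 1990.
\bibitem{LM} E. Lecouturier and C. Maire, \emph{Indivisibility of ray class groups of real quadratic fields}, arXiv:2606.16404.
\bibitem{Mi} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.
\bibitem{On} K. Ono, \emph{Indivisibility of class numbers of real quadratic fields}, Compositio Math. 119 (1999).
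\bibitem{Si} C. L. Siegel, \emph{Berechnung von Zetafunktionen an ganzzahligen Stellen}, Nachr. Akad. Wiss. G\"ottingen (1969).
\bibitem{Sp} T. A. Springer, \emph{Trigonometric sums, Green functions of finite groups and representations of Weyl groups}, Invent. Math. 36 (1976).
\bibitem{St} J. Sturm, \emph{On the congruence of modular forms}, Lecture Notes in Math. 1240, 1987.
\bibitem{Wi} A. Wiles, \emph{On class groups of imaginary quadratic fields}, J. London Math. Soc. 92 (2015).
\bibitem{Yu} Z. Yun, \emph{Orbital integrals and Dedekind zeta functions}, The Legacy of Srinivasa Ramanujan, Ramanujan Math. Soc., 2013.
\bibitem{Z1} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).
\bibitem{Z2} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. 193 (2021).
\end{thebibliography}

\end{document}
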